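\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\Sl}{\mathcal{S}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title[Nash--Kuiper theorem up to the Onsager exponent]{Global Nash--Kuiper theorem up to the Onsager exponent in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every short immersion of a compact Riemannian $n$-manifold in $\R^{n+1}$ is a uniform limit of $C^{1,\theta}$ isometric immersions, for every $n$ and every $\theta<1/3$. The same holds for embeddings. The best range in the literature is $\theta<1/(2n-1)$. For metrics of class $C^{0,\beta}$ with $\beta\leq 2/3$ we reach the sharp threshold $\beta/2$.
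\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,g)$ be a compact Riemannian manifold of dimension $n$, with or without boundary. A $C^1$ immersion $u:\M\to\R^{n+1}$ induces the metric $g_u=du\cdot du$. It is \emph{isometric} if $g_u=g$ and \emph{short} if $g_u\leq g$. By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, isometric immersions are uniformly dense among short ones. For $C^2$ immersions this is false because of the Gauss equation.

The basic quantitative question is to find the exponents $\theta$ for which the theorem survives in $C^{1,\theta}$. It fails for $\theta>2/3$, by Borisov's rigidity theorem for convex surfaces \cite{Bor59,CDS}. Two values have been proposed for the threshold. One is $1/3$, by analogy with Onsager's conjecture for the Euler equations \cite{Isett}; see the discussions in \cite{CHI,Inauen}. The other is $1/2$, see \cite{Gromov,DI,CI}. Neither value depends on the dimension.

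On the side of constructions, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} obtained the range $\theta<(1+n+n^2)^{-1}$ on balls, as announced by Borisov \cite{Bor65}. For discs this was raised to $\theta<1/5$ in \cite{DIS}. Cao and Sz\'ekelyhidi \cite{CS} carried both results over to compact manifolds. Cao, Hirsch and Inauen \cite{CHI} then reached $\theta<(1+n^2-n)^{-1}$ on Euclidean domains, which is the Onsager range when $n=2$. The current record is Inauen's range $\theta<(2n-1)^{-1}$ \cite{Inauen}. For higher codimension we refer to \cite{Kallen,CHIL,LL} and to the tables in \cite{IL}.

All these codimension one exponents tend to zero as $n\to\infty$. The reason is that corrugations in the $n$ directions share a single normal. They are therefore added one after the other, and each change of direction costs a jump in frequency. We show that this loss can be avoided altogether.

\begin{theorem}[Main Theorem]\label{t:main}
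Let $(\M,g)$ be a compact manifold of any dimension $n$ with a $C^1$ metric, and let $u:\M\to\R^{n+1}$ be a short immersion of class $C^1$. For every $\eps>0$ and every
\[
0<\theta<\tfrac13
\]
there is an isometric immersion $\bar u\in C^{1,\theta}(\M;\R^{n+1})$ with $\|\bar u-u\|_{0}<\eps$. When $u$ is an embedding, $\bar u$ may be taken to be an embedding.
\end{theorem}

The theorem does not decide between $1/3$ and $1/2$, and we make no claim about exponents above $1/3$. For rough metrics, however, the same proof finds the threshold exactly.

\begin{theorem}[H\"older metrics]\label{t:rough}
Let $0<\beta\leq 2/3$. If $g$ is only of class $C^{0,\beta}$, the conclusion of Theorem \ref{t:main} holds for every $\theta<\beta/2$. On the other hand, every compact manifold of dimension $n\geq2$ carries a $C^{0,\beta}$ metric with no $C^{1,\theta}$ isometric immersion in any Euclidean space for any $\theta>\beta/2$.
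\end{theorem}

The threshold $\beta/2$, including the obstruction, is due to K\"all\'en \cite{Kallen}, whose construction needs a large codimension. Theorem \ref{t:rough} says that for $\beta\leq 2/3$ codimension one is enough.

We now describe the method. To leading order, a normal displacement $v$ and a tangential displacement $w$ change the metric of a hypersurface with second fundamental form $B$ by
\[
Q_B(v,w)=dv^2-2vB+2\sym\nabla w .
\]
Suppose that the metric error $g-g_u$ contains a large square $\omega^2$, where $\omega$ is a $1$-form. For any function $\phi$,
\begin{equation}\label{e:key}
(\omega+d\phi)^2-\omega^2=Q_{\sym\nabla\omega}(\phi,\phi\omega).
\end{equation}
Thus $\omega$ behaves like an additional normal direction, with second fundamental form $\sym\nabla\omega$. A construction that removes the error in $m$ directions by corrugating the normal can equally be used to move that error into $\omega^2$, by purely tangential displacements. Meanwhile the true normal is free to remove the error in one further direction. Then the roles change: the true normal removes $\omega^2$, and the direction it has just treated supplies the next square. This leads from $m$ directions to $m+2$ with no loss of exponent.

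There are two difficulties. First, only some components of $d\phi$ can be added to $\omega$ without making it too large. The forms $\omega$ are therefore not closed, and we have to work with anisotropic moving frames instead of coordinates. Second, the two simultaneous processes disturb each other. The errors created by the true normal oscillate too fast to be passed to the $m$-dimensional construction at once. We set each of them aside for a fixed large number of steps. During this time it becomes slowly varying relative to the current frame, and below the exponent $1/3$ it is still small at the end.

Several tools come from earlier work. Proposition \ref{p:row} adapts to moving frames the iterated integration by parts of \cite{CHI}, together with K\"all\'en's absorption of errors into the amplitudes \cite{Kallen}. Its partition of unity is taken in a space of states, as in \cite{DS}. Our estimates are a form of H\"ormander's symbol classes for slowly varying metrics \cite[\S18.4]{Hor}. The reduction to the model operator $Q_B$ goes back to \cite{CHI} and was made systematic, on contractible domains, by Inauen and Lewicka \cite{IL}. Since our exponent is independent of the dimension, we can solve the model problem on a tubular neighbourhood of $\M$ in some $\R^d$. This replaces the induction over skeleta in \cite{CS}.

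Section \ref{s:prelim} introduces frames and the model problem. Section \ref{s:iter} contains the two constructions which use the normal. The induction on the number of directions is carried out in Section \ref{s:ind}, and the theorems are deduced in Section \ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write $\|\cdot\|_k$ and $\|\cdot\|_{k,\theta}$ for the $C^k$ and $C^{k,\theta}$ norms, and $\varphi_\ell$ for a standard symmetric mollifier supported in the ball of radius $\ell\leq1$. For integers $j,k\geq0$ and $0<\theta\leq1$ one has the local estimates (see \cite[Lemma 1]{CDS})
\begin{equation}\label{e:moll}
\begin{gathered}
\|f*\varphi_\ell\|_{j+k}\leq C\ell^{-k}\|f\|_j,\qquad
\|f-f*\varphi_\ell\|_0\leq C\ell^\theta\|f\|_{0,\theta},\\
\|(f_1f_2)*\varphi_\ell-(f_1*\varphi_\ell)(f_2*\varphi_\ell)\|_k\leq C\ell^{2\theta-k}\|f_1\|_{0,\theta}\|f_2\|_{0,\theta}.
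\end{gathered}
\end{equation}

Until the end of Section \ref{s:ind}, all objects are smooth on an arbitrary open set $U\subset\R^d$, and $\nabla$ is the Euclidean derivative. Products of $1$-forms are symmetric products. For a list $\zeta=(\zeta_1,\dots,\zeta_m)$ of $1$-forms we put $\zeta^2=\sum\zeta_i^2$. We denote by $\langle\zeta\rangle$ and $\langle\zeta\rangle^2$ the spans of the $\zeta_i$ and of the $\zeta_i\zeta_j$, with functions as coefficients. For a list $\tau$, we write $T\equiv T'$ mod $\tau$ if the tensors $T,T'$ agree on the common kernel of the $\tau_i$.

Each statement in Sections \ref{s:iter} and \ref{s:ind} contains a large parameter. The constants in its hypotheses are arbitrary but fixed. The constants in its conclusion, and the lower bound on the parameter, depend only on these constants, on $d$, and on the fixed exponents and integers. They never depend on the parameter, on $U$, or on the particular data. In those sections every statement is applied a number of times that is independent of the parameter, so the growth of constants is harmless.

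\subsection{Frames}
A \emph{frame} is a list $\E=(e_1,\dots,e_d)$ of $1$-forms that is a basis at each point. Let $|\cdot|_\E$ be the pointwise norm on tensors for which it is orthonormal. For a number $a>0$ we write
\[
T=O_\E(a)\quad\text{if}\quad|\nabla^kT|_\E\leq C_ka\ \text{ on $U$ for all }k\geq0.
\]
The frame is \emph{regular} if $\nabla e_i=O_\E(1)$ for all $i$. A frame $\F$ is \emph{finer} than $\E$, written $\F\succeq\E$, if $|e_i|_\F\leq C$ for all $i$. The following rules will be used constantly.
\begin{enumerate}
\item The bounds $O_\E$ multiply under products and are preserved by $\nabla$ and by contractions. If $f=O_\E(1)$ takes values in a fixed compact set near which $\Psi$ is smooth, then $\Psi(f)=O_\E(1)$.
\item If $\F\succeq\mu\E$ with $\mu\geq1$, a covariant tensor of order $k$ that is $O_\E(a)$ is $O_\F(\mu^{-k}a)$.
\item If $\E$ is regular, the $e_i$ and the dual vector fields $X_i$ are $O_\E(1)$. Hence a tensor is $O_\E(a)$ if and only if its components in $\E$ are $O_\E(a)$.
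\end{enumerate}
The first two follow from the definition and the chain rule. The third follows by differentiating $e_j(X_i)=\delta_{ij}$.

\subsection{The model problem}
To include one-sided hypersurfaces we fix a Euclidean line bundle $L$ over $U$. Its sections are locally functions up to a constant sign. So their derivatives are defined, and the product of two sections is a function. We assume that finitely many sections $s_j$ are given with
\[
\textstyle\sum_j s_j^2=1,\qquad s_j=O(1)
\]
in every frame under consideration. This bound passes to finer frames, and all frames that we construct are finer than the initial one. For the trivial bundle we take $s_1=1$.

A \emph{pair} $(B,D)$ consists of an $L$-valued and a real-valued symmetric $2$-tensor. They model the second fundamental form and the metric error. A \emph{correction} $(v,w)$ consists of a section of $L$ and a $1$-form. It acts by
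\begin{gather*}
(B,D)\mapsto\big(B+\nabla^2v,\ D-Q_B(v,w)\big),\\
Q_B(v,w)=dv^2-2vB+2\sym\nabla w.
\end{gather*}
We call it \emph{bounded in} $\E$ if $v,w=O_\E(1)$. To \emph{renormalise by} $A\in(0,1]$ is to replace $(B,D)$ by $(B/A,D/A^2)$. Direct computation gives
\begin{gather*}
Q_B(v_1,w_1)+Q_{B+\nabla^2v_1}(v_2,w_2)=Q_B(v_1+v_2,\,w_1+w_2-v_2\,dv_1),\\
Q_B(Av,A^2w)=A^2Q_{B/A}(v,w).
\end{gather*}
Hence a finite sequence of corrections and renormalisations amounts to one correction followed by one renormalisation. If each correction is bounded in $\E$, so is the composite.

\begin{definition}\label{d:adm}
A pair $(B,D)$ is \emph{admissible} for the frame $\E=(\tau,\zeta)$ if $\E$ is regular, the forms $\zeta_i$ are constant, $B,D=O_\E(1)$, and
\[
D\equiv\textstyle\sum D_{ij}\zeta_i\zeta_j\mod\tau,\qquad (D_{ij})\geq C^{-1}\mathrm{Id}.
\]
We call the forms $\zeta_i$ \emph{active} and the forms $\tau_i$ \emph{passive}. Either list may be empty.
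\end{definition}

\subsection{Decomposition into primitive metrics}
We use Nash's lemma \cite[Lemma 1]{Nash} in the following form. It follows from the local version \cite[Lemma 3]{CDS} by a partition of unity made of squares.

\begin{lemma}\label{l:dec}
For each compact set $\mathcal K$ of positive definite $m\times m$ matrices there are finitely many vectors $y_l\in\R^m$ and smooth functions $a_l$ such that $H=\sum_la_l(H)^2\,y_l\otimes y_l$ for all $H\in\mathcal K$.
\end{lemma}

\section{Iteration propositions}\label{s:iter}

\subsection{Adding a general metric at polynomial cost}
The first proposition is the classical stage. Its loss depends on the dimension, but it will only be used to start a long iteration.

\begin{proposition}\label{p:crude}
Let $(B,D)$ be admissible for $\E=(\tau,\zeta)$, and let $X_i$ be the dual vector fields. There is an integer $N$, independent of $\mu$, such that for every $\mu\geq1$ there is a correction which satisfies, with $\F=\mu^N\E$,
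\begin{gather*}
v,\,w,\,X_iv=O_\F(1),\qquad\nabla^2v=O_\F(\mu^{-N}),\\
D-Q_B(v,w)\equiv O_\F(\mu^{-2N-1})\mod\tau.
\end{gather*}
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:dec} and multiply by $\sum s_j^2=1$. This gives $D\equiv\sum_{l=1}^Na_l^2\xi_l^2$, with sections $a_l=O_\E(1)$ and constant forms $\xi_l=O_\E(1)$. Apply successively the corrections
\[
v_l=\sqrt2\,\mu^{-l}a_l\sin(\mu^l\xi_l\cdot x),\qquad
w_l=-\tfrac14\mu^{-l}a_l^2\sin(2\mu^l\xi_l\cdot x)\,\xi_l .
\]
We have $v_l,w_l,X_iv_l=O_\F(1)$. The components in $\E$ of $B_l=B+\nabla^2(v_1+\dots+v_l)$ are $O_\F(\mu^l)$. Since $2\cos^2t-\cos2t=1$, those of $Q_{B_{l-1}}(v_l,w_l)-a_l^2\xi_l^2$ are $O_\F(\mu^{-1})$. Components of $2$-tensors in $\F$ are $\mu^{-2N}$ times those in $\E$, and the claim follows.
\end{proof}

\subsection{Removing one row of the error}
Let $\E=(e_1,\dots,e_d)$ be a frame, put $\G=(\mu^{-1}e_1,e_2,\dots,e_d)$, and assume
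\begin{equation}\label{e:slowframe}
\nabla e_i=O_\G(1),\qquad i=1,\dots,d.
\end{equation}
Both frames are then regular. We write $T=\Sl(a)$ if the components of $T$ in $\E$ are $O_\G(a)$. This implies $T=O_\E(a)$, and it says in addition that $T$ varies slowly along the first dual vector field $X_1$ of $\E$. Indeed, for a function $f$,
\begin{equation}\label{e:slow}
f=\Sl(a)\quad\Longrightarrow\quad X_jf=\Sl(a),\quad X_1f=\Sl(a/\mu).
\end{equation}
Likewise $\nabla e_i=\Sl(1)$, and its components with an index $1$ are $\Sl(1/\mu)$.

\begin{proposition}\label{p:row}
Assume \eqref{e:slowframe}. Let $B=\Sl(1)$, let $\alpha=\Sl(1/\mu)$ be a $1$-form, and fix an integer $N$. For large $\mu$ there is a correction, bounded in $\E$, such that
\[
Q_B(v,w)=e_1^2+e_1\alpha+T+e_1\alpha',
\]
where $T\in\langle e_2,\dots,e_d\rangle^2$, $T=O_\E(1)$ and $\alpha'=O_\E(\mu^{-N})$.
\end{proposition}

\begin{proof}
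A bounded correction has $Q_B(v,w)=O_\E(1)$. So it suffices to arrange
\begin{equation}\label{e:rowgoal}
Q_B(v,w)(X_1,\cdot)=\gamma_0+O_\E(\mu^{-N}),
\end{equation}
where $\gamma_0=(e_1^2+e_1\alpha)(X_1,\cdot)=e_1+\Sl(1/\mu)$.

\emph{Localisation.} Regard $\E(x)$ as the matrix with rows $e_i(x)$. Give $GL(d)$ a right invariant Riemannian metric. Choose a maximal $\eps_0$-separated set of constant frames $\E_p=(e_{p,1},\dots,e_{p,d})$, where $\eps_0=\eps_0(d)$ is small. By comparison of volumes, each ball $B_{3\eps_0}(\E_p)$ meets a bounded number of the others. We can therefore colour these balls with a bounded number of colours, so that distinct balls of the same colour are disjoint.

Put $M_p(x)=\E(x)\E_p^{-1}$ and $V_p=\{x:M_p(x)\in B_{3\eps_0}(\mathrm{Id})\}$. The entries of $dM_p\,M_p^{-1}$ are the $1$-forms $(\nabla e_i)(\cdot,X_j)=O_\G(1)$. Hence $M_p^{\pm1}=O_\G(1)$ on $V_p$. Take $\chi\in C_c^\infty(B_{2\eps_0}(\mathrm{Id}))$ equal to $1$ on $B_{\eps_0}(\mathrm{Id})$, and set
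\[
\chi_p=\chi(M_p)\Big(\sum_{p'}\chi(M_{p'})^2\Big)^{-1/2}.
\]
Then $\chi_p=\Sl(1)$ is supported in $V_p$, and $\sum\chi_p^2=1$.

Fix a basis $y_1,\dots,y_d$ of $\R^d$ whose first entries equal $1$ and whose sum is $(d,0,\dots,0)$. Define constant forms $\xi_{p,l}=\sum_iy_{l,i}e_{p,i}$. If $\eps_0$ is small, then $\frac12\leq\xi_{p,l}(X_1)\leq2$ on $V_p$. Moreover, every $\gamma$ with $|\gamma-e_1|_\E\leq\eps_0$ can be written there as
\[
\gamma=\sum_lb_{p,l}(\gamma)\,\xi_{p,l}(X_1)\,\xi_{p,l},\qquad b_{p,l}(\gamma)\geq\frac1{2d},
\]
where $b_{p,l}$ is linear with coefficients $\Sl(1)$.

To each triple $\iota=(p,j,l)$ assign a number $k_\iota\in\{10,10^2,\dots\}$ which depends only on $j$, $l$ and the colour of $p$, and which determines these three data. The $k_\iota$ are bounded. Set
\[
\xi_\iota=k_\iota\xi_{p,l},\qquad a_\iota(\gamma)=k_\iota^{-1}\chi_ps_j\sqrt{b_{p,l}(\gamma)},
\]
so that $\sum a_\iota^2\,\xi_\iota(X_1)\xi_\iota=\gamma$. On $V_p\cap V_{p'}$ we have
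\begin{equation}\label{e:nonres}
|\xi_\iota(X_1)|\geq1,\qquad|(\xi_\iota\pm\xi_{\iota'})(X_1)|\geq1\quad\text{for }\iota\neq\iota'.
\end{equation}

\emph{Amplitudes.} Let $v=\sqrt2\sum a_\iota(\gamma)\cos(\xi_\iota\cdot x)$, where $\gamma=e_1+\Sl(1/\mu)$ is to be chosen. Then $v=O_\E(1)$ and
\begin{equation}\label{e:expand}
dv^2-2vB=\sum_\iota\big(a_\iota^2\xi_\iota^2+(da_\iota)^2\big)+\sum\operatorname{Re}\big(We^{i\xi\cdot x}\big).
\end{equation}
In the last sum a bounded number of terms is present at each point. Each has $W=\Sl(1)$. By \eqref{e:nonres}, its constant form $\xi$ satisfies $\xi=\Sl(1)$ and $|\xi(X_1)|\geq1$ near the support of $W$.

The contraction of the first sum with $X_1$ is $\gamma+\Phi(\gamma)$, where $\Phi(\gamma)=\sum(X_1a_\iota)\,da_\iota$. By \eqref{e:slow} we have $\Phi(\gamma)=\Sl(1/\mu)$, and $\gamma-\gamma'=\Sl(a)$ implies $\Phi(\gamma)-\Phi(\gamma')=\Sl(a/\mu)$. Define $\gamma_{k+1}=\gamma_0-\Phi(\gamma_k)$. Then $\gamma_{k+1}-\gamma_k=\Sl(\mu^{-k-1})$ for $k\leq N$. The choice $\gamma=\gamma_N$ gives $\gamma+\Phi(\gamma)=\gamma_0+\Sl(\mu^{-N})$.

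\emph{Oscillating terms.} Consider one term $We^{i\xi\cdot x}$, and let subscripts now denote components in $\E$. Define a $1$-form $h$ by
\[
h_1=\frac{W_{11}}{2i\xi_1},\qquad h_j=\frac{W_{1j}-ih_1\xi_j}{i\xi_1}\quad(j\geq2).
\]
The first row of $We^{i\xi\cdot x}-2\sym\nabla(he^{i\xi\cdot x})$ is then that of $W'e^{i\xi\cdot x}$, where $W'=-2\sym\nabla h$. If the first row of $W$ is $\Sl(a)$, then $h=\Sl(a)$, and \eqref{e:slow} gives
\[
W'_{11}=\Sl(a/\mu),\qquad W'_{1j}=-X_jh_1+\Sl(a/\mu)=\Sl(a)\quad(j\geq2).
\]
When we repeat the operation with $W'$, the new $h_1$ is $\Sl(a/\mu)$. So two operations reduce the whole first row to $\Sl(a/\mu)$, and $2N$ operations reduce it to $\Sl(\mu^{-N})$. Supports do not increase. Let $w$ be minus the sum of all the forms $\operatorname{Re}(he^{i\xi\cdot x})$ obtained from \eqref{e:expand} in this way. Then $w=O_\E(1)$ and \eqref{e:rowgoal} holds.
\end{proof}

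\section{Inductive construction of a stage}\label{s:ind}

The following proposition is the core of the paper. It multiplies the active frequencies by $\lambda^3$ and reduces the active part of the error by almost $\lambda^2$. The passive frequencies grow only by $\lambda^2$, which is essential for the induction.

\begin{proposition}[Stage]\label{p:stage}
Let $m$ be even and $0<\sigma\leq1$. Let $(B,D)$ be admissible for a frame $\E=(\tau,\zeta)$ with $m$ active forms and dual vector fields $X_1,\dots,X_d$. For large $\lambda$ there is a correction which satisfies, with $\E^+=(\lambda^2\tau,\lambda^3\zeta)$,
\begin{gather}
v,\,w,\,X_iv=O_{\E^+}(1),\qquad\nabla^2v=O_{\E^+}(\lambda^{\sigma-4}),\label{e:stage1}\\
D-Q_B(v,w)\equiv O_{\E^+}(\lambda^{2\sigma-8})\mod\tau.\label{e:stage2}
\end{gather}
\end{proposition}

For $m=0$ take $v=w=0$. In the rest of this section we assume the proposition for $m$ and all $\sigma$, and we prove it for $m+2$ and a given $\sigma$. The letter $\zeta$ denotes a list of $m$ constant forms, and all congruences are mod $\tau$.

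\subsection{Parameters}
Put $\eta=\sigma/4$ and fix an integer $J\geq6/\eta$. This is the number of steps for which errors are set aside. With a large parameter $K$, let
\begin{gather*}
A=K^{\eta-4},\qquad\rho=AK^3=K^{\eta-1},\qquad\kappa=K^{5-J},\\
\eps_j=\kappa^2\rho^{-2j},\qquad r=\kappa^2/(K^{4-2\eta}-1).
\end{gather*}
Since $\eta\leq1/4$ and $\eta J\geq6$,
\begin{equation}\label{e:param}
r\leq\eps_0\leq\dots\leq\eps_J=K^{10-2\eta J}\leq K^{-2},\qquad K^8\rho^J\leq K^{-2}.
\end{equation}
Next fix an integer $M\geq3(4J+4)/\eta$, and let
\[
\Gamma=K^{4J+4},\qquad R=\Gamma K^M,\qquad A_*=A^M/\Gamma,\qquad P=(A_*R^3)^{-1}.
\]
We have $A_*R^4=\Gamma^3K^{\eta M}$ and $\Gamma^3\leq K^{\eta M}$. Therefore
\begin{equation}\label{e:param2}
R^{-4}\leq A_*\leq R^{2\eta-4},\qquad K\leq P\leq R.
\end{equation}

\subsection{Adapted pairs}
Consider a frame $(\tau,\pi,\omega,\zeta)$, where $\pi$ and $\omega$ are single $1$-forms. The row of $\pi$ will be treated by the normal, and $\omega^2$ will absorb the error in the directions $\zeta$. We associate with this frame the frames
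\begin{equation}\label{e:Ej}
\E_j=(\tau,\ K^{-2j}\pi,\ \rho^j\omega,\ \zeta),\qquad \E_0\succeq\E_1\succeq\dots\succeq\E_J .
\end{equation}

\begin{definition}\label{d:adapted}
The pair $(B,D)$ is \emph{adapted} to $(\tau,\pi,\omega,\zeta)$ if
\begin{gather}
\nabla\tau_i,\ \nabla\pi,\ \nabla\omega=O_{\E_J}(1),\label{e:ad1}\\
B=O_{\E_0}(\kappa),\label{e:ad2}\\
D\equiv\omega^2+\zeta^2+r\pi^2+H+\sum_{j=0}^{J-1}T_j+\pi\alpha,\label{e:ad3}
\end{gather}
where $H\in\langle\zeta\rangle^2$, $T_j\in\langle\omega,\zeta\rangle^2$, and
\[
H=O_{\E_J}(K^{-\eta}),\qquad T_j=O_{\E_j}(\eps_j),\qquad\alpha=O_{\E_0}(K^{-2J}).
\]
\end{definition}

By \eqref{e:ad1}, all the frames $\E_j$ are regular. The tensor $T_j$ is the error created by the normal $j$ steps earlier.

\subsection{A single step}

\begin{lemma}\label{l:step}
Let $(B,D)$ be adapted to $(\tau,\pi,\omega,\zeta)$, and let $K$ be large. There is a correction after which the pair, renormalised by $A$, is adapted to a frame
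\[
(\tau',\pi',\omega',\zeta')=(K^2\tau,\ K^2\pi,\ \omega',\ K^3\zeta).
\]
The correction is bounded in this frame, and $A\omega'=c\,\omega+\sum a_i\zeta_i$ with functions $\frac12\leq c\leq2$ and $|a_i|\leq C$.
\end{lemma}

\begin{proof}
\emph{1. Using $\omega$ as a normal.} The pair
\[
\hat B=\sym\nabla\omega,\qquad\hat D=(1-\rho^2)\zeta^2+H
\]
is admissible for $\E_J$, with the trivial line bundle and with active forms $\zeta$. Apply the induction hypothesis with $(K,\eta/2)$ in place of $(\lambda,\sigma)$. We obtain a correction $(\phi,\psi)$ and the regular frame
\[
\E^+=(\tau',\ K^{-2J}\pi',\ K^2\rho^J\omega,\ \zeta')\succeq K^2\E_J .
\]
We have $\nabla^2\phi=O_{\E^+}(A)$. The remainder $Z=\hat D-Q_{\hat B}(\phi,\psi)$ is $O_{\E^+}(1)$, and its $\zeta'_i\zeta'_j$ components are $O_{\E^+}(A^2K^{-\eta})$. Expanding $d\phi$ in $\E_J$, we write
\[
d\phi\equiv bK^{-2J}\pi+\vartheta,\qquad\vartheta=b_0\rho^J\omega+\sum_{i=1}^m b_i\zeta_i,
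\]
where $b,b_0,b_i=O_{\E^+}(1)$ by \eqref{e:stage1}. We claim that
\begin{equation}\label{e:dtheta}
\nabla\vartheta=O_{\E^+}(A).
\end{equation}
Indeed, let $f_i$ be the forms of $\E_J$ and $Y_i$ the dual vector fields. Then $\nabla f_i=O_{\E^+}(K^{-4})$, so that
\[
\sum d(Y_i\phi)\otimes f_i=\nabla^2\phi-\sum(Y_i\phi)\nabla f_i=O_{\E^+}(A).
\]
The $f_i$ are constant multiples of the forms of $\E^+$, so each term on the left is $O_{\E^+}(A)$ separately. This proves \eqref{e:dtheta}.

By \eqref{e:key},
\[
\omega^2+\hat D=(\omega+d\phi)^2+Z+2\sym\nabla(\psi-\phi\omega).
\]
Apply the correction $(0,\psi-\phi\omega)$ to $(B,D)$ and renormalise by $A$. With $\tilde\omega=(\omega+\vartheta)/A$, the result is the pair $(B/A,D_1)$, where
\begin{equation}\label{e:D1}
\begin{split}
D_1\equiv{}&\big(\tilde\omega+A^{-1}bK^{-2J}\pi\big)^2+\zeta'^2\\
&+A^{-2}\Big(Z+r\pi^2+\sum_{j=0}^{J-1}T_j+\pi\alpha\Big).
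\end{split}
\end{equation}

\emph{2. Change of frame.} Let $\tE_j$ be the frames \eqref{e:Ej} associated with $(\tau',\pi',\tilde\omega,\zeta')$. Since $A=\rho K^{-3}$,
\begin{equation}\label{e:inverse}
\omega=K^{-3}(1+b_0\rho^J)^{-1}\Big(\rho\,\tilde\omega-\sum_{i=1}^m b_i\zeta_i'\Big).
\end{equation}
Together with $K^{-2j}\pi=K^{-2(j+1)}\pi'$, this gives
\[
\tE_J\succeq\E^+,\qquad\tE_{j+1}\succeq\E_j\quad(0\leq j<J).
\]
The derivatives in \eqref{e:ad1} are $O_{\E^+}(K^{-4})$. In view of \eqref{e:dtheta},
\begin{equation}\label{e:newreg}
\nabla\tau_i',\ \nabla\pi',\ \nabla\tilde\omega=O_{\tE_J}(1).
\end{equation}
In particular all $\tE_j$ are regular.

By \eqref{e:inverse}, the forms $\rho^j\omega$ and $\zeta_i$ are combinations of $\rho^{j+1}\tilde\omega$ and $\zeta'$ with coefficients $O_{\tE_J}(K^{-3})$. As $A^{-2}K^{-6}=\rho^{-2}$, we conclude that
\begin{equation}\label{e:shift}
T'_{j+1}:=A^{-2}T_j=O_{\tE_{j+1}}(\eps_{j+1}),\qquad T'_{j+1}\in\langle\tilde\omega,\zeta'\rangle^2.
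\end{equation}
The tensors $T_1',\dots,T'_{J-1}$ are kept for the next step. The oldest one, $T_J'$, is now controlled in the coarsest frame and can be absorbed.

\emph{3. Completing the square.} In this part all bounds refer to $\tE_J$. Expand $Z$ in the frame $\E^+$. By \eqref{e:inverse}, the form $K^2\rho^J\omega$ is a combination of $\rho^J\tilde\omega$ with coefficient $O(1)$ and of the $\zeta_i'$ with coefficients $O(\rho^J)$. Using $A^{-2}\leq K^8$, \eqref{e:param} and \eqref{e:shift}, we find
\[
A^{-2}Z+T_J'\equiv c_0\tilde\omega^2+2\tilde\omega\gamma+H_1+K^{-2J}\pi'\gamma',
\]
where $\gamma\in\langle\zeta'\rangle$, $H_1\in\langle\zeta'\rangle^2$, and
\begin{gather*}
c_0=O(K^8\rho^{2J}),\qquad\gamma=O(K^8\rho^J),\\
H_1=O(K^{-\eta}),\qquad\gamma'=O(K^8).
\end{gather*}
Define
\[
\omega'=(1+c_0)^{1/2}\tilde\omega+(1+c_0)^{-1/2}\gamma,\qquad H'=H_1-(1+c_0)^{-1}\gamma^2.
\]
Then $H'=O(K^{-\eta})$. Since $\tilde\omega=O(\rho^{-J})$, we have $\omega'-\tilde\omega=O(K^8\rho^J)=O(K^{-2})$. Let $\E_j'$ be the frames associated with $(\tau',\pi',\omega',\zeta')$. It follows that $\E_j'\succeq\tE_j\succeq\E_j'$, and that \eqref{e:newreg} implies \eqref{e:ad1} for the new frame. The form $A\omega'$ is of the stated type. Finally $A^{-2}r\pi^2=(r+\kappa^2)\pi'^2$ by the choice of $r$. So \eqref{e:D1} becomes
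\begin{equation}\label{e:D2}
D_1\equiv\omega'^2+\zeta'^2+r\pi'^2+H'+\sum_{j=1}^{J-1}T_j'+\big(\kappa^2\pi'^2+\pi'\alpha_1\big),
\end{equation}
where
\[
\alpha_1=K^{-2J}\big(2A^{-1}K^{-2}b\,\tilde\omega+A^{-2}K^{-2J-4}b^2\pi'+\gamma'\big)+A^{-2}K^{-2}\alpha .
\]

\emph{4. Using the normal.} We apply Proposition \ref{p:row} in the frame $\E_0'$, with $e_1=\pi'$, $\mu=K^2$ and $N=5$. Here $\G=(\pi,\tau',\omega',\zeta')$, which is finer than both $\E_J'$ and $\E_0$. Hence \eqref{e:slowframe} holds, and every tensor that is $O_{\E_J'}(a)$ is $\Sl(a)$. Moreover $\tilde\omega=\Sl(1)$, and by \eqref{e:inverse} all forms of $\E_0$ are $\Sl(K^{-2})$. Expanding $B$ and $\alpha$ in $\E_0$, we obtain
\[
B/A=\Sl(\kappa K^{-4}/A)=\Sl(\kappa),\qquad\alpha_1=\Sl(K^{8-2J})=\Sl(\kappa^2/\mu).
\]
So the proposition applies to $B/(A\kappa)$ and $\alpha_1/\kappa^2$. It yields $v,w=O_{\E_0'}(1)$ with
\[
\kappa^2\pi'^2+\pi'\alpha_1-Q_{B/A}(\kappa v,\kappa^2w)\equiv T_0'+\pi'\alpha',
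\]
where $T_0'\in\langle\omega',\zeta'\rangle^2$ is $O_{\E_0'}(\eps_0)$ and $\alpha'=O_{\E_0'}(\kappa^2K^{-10})=O_{\E_0'}(K^{-2J})$. After the correction $(\kappa v,\kappa^2w)$, formula \eqref{e:D2} takes the form \eqref{e:ad3}, and $B/A+\kappa\nabla^2v$ satisfies \eqref{e:ad2}. Both corrections that we used are bounded in $\E_0'$.
\end{proof}

\subsection{Exchanging two directions}
We now include the two additional active forms, which we call $\xi$ and $\hat\xi$.

\begin{definition}\label{d:pol}
Let $(\tau,\xi,\hat\xi,\zeta)$ be a frame in which $\xi,\hat\xi,\zeta$ are constant. The pair $(B,D)$ is \emph{polarised} with respect to it if there is a form
\[
\pi=P\Big(c\,\xi+\sum a_i\zeta_i\Big),\qquad C^{-1}\leq c\leq C,\quad|a_i|\leq C,
\]
such that the frame $\E=(\tau,\pi,\hat\xi,\zeta)$ is regular, and
\[
B=O_\E(1),\qquad D\equiv\pi^2+\hat\xi^2+\zeta^2+O_\E(K^{-2}).
\]
We call $\E$ the \emph{polarising frame}. Only pointwise bounds are imposed on the functions $c$ and $a_i$.
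\end{definition}

Thus a polarised error consists of one large square and a smaller remainder. The next lemma removes this square and collects most of the remainder in a new one. Note that $\xi$ and $\hat\xi$ change places.

\begin{lemma}\label{l:phase}
Let $(B,D)$ be polarised with respect to $(\tau,\xi,\hat\xi,\zeta)$, and let $K$ be large. There is a correction after which the pair, renormalised by $A_*$, is polarised with respect to $(R^2\tau,R^3\hat\xi,R^3\xi,R^3\zeta)$. It is bounded in the new polarising frame.
\end{lemma}

\begin{proof}
We set aside the constant tensor $D_0=P^{-2}(\xi^2+\zeta^2)$ and work with $(B,D-D_0)$. Since $|\xi|_\E\leq C$ and $P\geq K$, we have $D_0=O_\E(K^{-2})$. As $r\leq K^{-2}$,
\[
D-D_0\equiv(\pi^2+\pi\alpha_0)+r\pi^2+\hat\xi^2+\zeta^2+W_0,
\]
with $W_0\in\langle\hat\xi,\zeta\rangle^2$ and $\alpha_0,W_0=O_\E(K^{-2})$.

\emph{1. Removing the large square.} Apply Proposition \ref{p:row} in the frame $\F=(K^2\pi,K\tau,K\hat\xi,K\zeta)$, with $\mu=K$ and $N=2J$. Here $\G=K\E$, so \eqref{e:slowframe} holds. We use the data $K^2B=\Sl(1)$ and $K^2\alpha_0=\Sl(1/K)$, and we apply the resulting correction in the form $(K^{-2}v,K^{-4}w)$. The corrected pair satisfies
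\[
B=O_\F(K^{-2}),\qquad D-D_0\equiv r\pi^2+\hat\xi^2+\zeta^2+W+\pi\alpha,
\]
where $\alpha=O_\F(K^{-2J-2})$ and $W\in\langle\hat\xi,\zeta\rangle^2$ has coefficients $O_\F(K^{-2})$. Completing the square, write
\[
\hat\xi^2+\zeta^2+W=\omega^2+\zeta^2+H .
\]
Here $\omega-\hat\xi\in\langle\hat\xi,\zeta\rangle$ and $H\in\langle\zeta\rangle^2$ have coefficients $O_\F(K^{-2})$.

\emph{2. Rescaling.} The frames \eqref{e:Ej} associated with $\Gamma(\tau,\pi,\omega,\zeta)$ satisfy
\[
\E_0\succeq\Gamma K^{-2}\F,\qquad\E_J\succeq\Gamma K^{-2J-2}\F=\Gamma^{1/2}\F.
\]
Since $\nabla\tau_i,\nabla\pi,\nabla\omega=O_\F(1)$, condition \eqref{e:ad1} holds for this frame. Also
\begin{gather*}
\Gamma B=O_{\E_0}(K^2/\Gamma)=O_{\E_0}(\kappa),\\
\Gamma\alpha=O_{\E_0}(K^{-2J}),\qquad\Gamma^2H=O_{\E_J}(K^{-2}).
\end{gather*}
So $(B,D-D_0)$, renormalised by $1/\Gamma$, is adapted to $\Gamma(\tau,\pi,\omega,\zeta)$, with all $T_j=0$.

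\emph{3. Iteration.} Apply Lemma \ref{l:step} $M$ times. The total renormalisation is then by $A_*$, and the resulting pair is adapted to a frame
\[
\F'=(\Gamma K^{2M}\tau,\ \Gamma K^{2M}\pi,\ \pi',\ \Gamma K^{3M}\zeta).
\]
Since $AK^3\leq1$, the formula for $\omega'$ in that lemma gives by induction
\[
\pi'=A_*^{-1}\Big(c'\hat\xi+\sum a_i'\zeta_i\Big)=P\Big(c'R^3\hat\xi+\sum a_i'R^3\zeta_i\Big),
\]
with $C^{-1}\leq c'\leq C$ and $|a_i'|\leq C$. We show that
\[
\E'=(R^2\tau,\ \pi',\ R^3\xi,\ R^3\zeta)
\]
is a polarising frame. By \eqref{e:param2} we have $|\pi|_{\E'}\leq CPR^{-3}\leq CR^{-2}$ and $|\hat\xi|_{\E'}\leq CR^{-3}$. Moreover $\Gamma K^{2M}\leq R^2$ and $\Gamma K^{3M}=R^3/\Gamma^2$. Hence $\E'\succeq R^2\E$ and $\E'\succeq\F'$. The first relation bounds $\nabla(R^2\tau_i)$ and the second bounds $\nabla\pi'$, so $\E'$ is regular. The second relation also gives the required bounds on $B$ and on the correction.

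It remains to examine the terms of \eqref{e:ad3} for the final pair. The first is $\pi'^2$. The terms $(\Gamma K^{3M}\zeta)^2$ and $H$ are $O_{\E'}(\Gamma^{-4})$. All the others are $O_{\F'}(K^{-2})$ by \eqref{e:param}. Adding back $A_*^{-2}D_0=(R^3\xi)^2+(R^3\zeta)^2$ gives the form required in Definition \ref{d:pol}.
\end{proof}

\subsection{Conclusion}
Let $(B,D)$ be admissible for $\E=(\tau,\xi,\hat\xi,\zeta)$, with the $m+2$ active forms $\xi,\hat\xi,\zeta$. Put
\[
t=R^{-6},\qquad D_*=t^2(P^2\xi^2+\hat\xi^2+\zeta^2).
\]
For large $K$ the pair $(B,D-D_*)$ is still admissible. Apply Proposition \ref{p:crude} to it with $\mu=R^{13}$. Let $N$ be the resulting integer, and set
\begin{gather*}
\Lambda=\mu^N/t=R^{13N+6},\qquad A_0=t/\Lambda,\\
\F_i=\Lambda\,(R^{2i}\tau,\ R^{3i}\xi,\ R^{3i}\hat\xi,\ R^{3i}\zeta).
\end{gather*}
The frames $\F_i$ are regular. After this correction and renormalisation by $A_0$, the pair $(B,D)$ satisfies
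\[
B=O_{\F_0}(1),\qquad D\equiv\Lambda^2(P^2\xi^2+\hat\xi^2+\zeta^2)+O_{\F_0}(t^{-2}\mu^{-1}).
\]
As $t^{-2}\mu^{-1}=R^{-1}\leq K^{-2}$, it is polarised with respect to $\F_0$, with $\pi=P\Lambda\xi$.

Now apply Lemma \ref{l:phase} $I$ times, where $I$ is fixed below. After $i$ applications the pair is polarised with respect to $\F_i$, up to the order of two forms. Since $P\leq R$, the frame $\F_{i+1}$ is finer than the polarising frame. In the original normalisation the $i$-th correction therefore satisfies
\[
v_i=O_{\F_{i+1}}(A_0A_*^{i-1}),\qquad w_i=O_{\F_{i+1}}(1).
\]
Each $X_j$ is a dual vector field of $\F_{i+1}$ multiplied by a constant not exceeding $\Lambda R^{3(i+1)}$. Hence
\[
X_jv_i=O_{\F_{i+1}}\big(tR^6(A_*R^3)^{i-1}\big)=O_{\F_{i+1}}(1).
\]

Let $(v,w)$ be the composite of all the corrections, and put
\[
\lambda=\Lambda R^{I+1}=R^{I+13N+7}.
\]
The frame $\E^+=(\lambda^2\tau,\lambda^3\xi,\lambda^3\hat\xi,\lambda^3\zeta)$ is finer than $\F_{I+1}$. So $v,w,X_jv=O_{\E^+}(1)$, and
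\[
B+\nabla^2v=O_{\E^+}(A_*^I),\qquad D-Q_B(v,w)\equiv O_{\E^+}(A_*^{2I}),
\]
where $(B,D)$ again denotes the original pair. Since $2\eta<\sigma$, we can choose $I$ independently of $K$ so that
\[
(4-2\eta)I\geq(4-\sigma)(I+13N+7).
\]
Then $A_*^I\leq\lambda^{\sigma-4}$ by \eqref{e:param2}. As $B=O_{\E^+}(\lambda^{-4})$, we obtain \eqref{e:stage1} and \eqref{e:stage2}. Finally, $\lambda$ is a fixed positive power of $K$, so every large $\lambda$ arises in this way. This proves Proposition \ref{p:stage}.\qed

\section{Proof of the main theorems}\label{s:proof}

We prove the two existence statements together. Let $g\in C^{0,\beta}$ with $0<\beta\leq1$, and fix
\[
\theta<\theta_1<\min\{\tfrac13,\tfrac\beta2\},\qquad\sigma=\tfrac23-2\theta_1 .
\]
Let $\widehat\M$ be $\M$ if it is closed, and its double otherwise. Extend $g$ to a $C^{0,\beta}$ metric on $\widehat\M$. Embed $\widehat\M$ smoothly in some $\R^d$ with $d$ even, and let $\Pi$ be the nearest point projection on a tubular neighbourhood. Put
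\[
\Omega(s)=\{x\in\widehat\M:\operatorname{dist}(x,\M)<s\}.
\]
For a map or a covariant tensor $f$ on $\Omega(s)$, let $f_\ell$ be the restriction of $(\Pi^*f)*\varphi_\ell$ to $\Omega(s-2\ell)$.

We say that a smooth map $u:\Omega(8\ell)\to\R^{n+1}$ is \emph{$(\delta,\ell)$-short} if
\begin{equation}\label{e:short}
\tfrac34\delta g\leq g-g_u\leq\tfrac54\delta g,\qquad\|u\|_2\leq c_*\delta^{1/2}\ell^{-1}.
\end{equation}
Here $c_*\in(0,1)$ is a small constant depending only on $\widehat\M$ and $g$.

\begin{proposition}\label{p:geo}
There are $\lambda\geq2$, $\delta_*\in(0,1)$ and $C$ with the following property. Let $\delta\leq\delta_*$, $\delta'=\lambda^{-6\theta_1}\delta$, $\ell^\beta\leq c_*\delta'$ and $\ell'=\lambda^{-3}\ell$. For every $(\delta,\ell)$-short map $u$ there is a $(\delta',\ell')$-short map $u'$ with
\[
\|u'-u\|_0\leq C\ell,\qquad\|u'-u\|_1\leq C\delta^{1/2}.
\]
\end{proposition}

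\begin{proof}
We fix first $c_*$, then $\lambda$, then $\delta_*$. Constants $C,C_k$ are independent of these choices. Note that $\delta'=\lambda^{3\sigma-2}\delta$ and $\ell\leq\delta$. On $\Omega(6\ell)$ let $\tilde u=u_\ell$, and define $D$ by
\[
\delta D=(1-\delta')g_\ell-g_{\tilde u}=(g-g_u)_\ell+\big((g_u)_\ell-g_{\tilde u}\big)-\delta'g_\ell .
\]
By \eqref{e:moll}, the middle term is at most $C_kc_*^2\delta\ell^{-k}$ in $C^k$. So for small $c_*$, large $\lambda$ and small $\delta_*$,
\[
D\geq\tfrac14g,\qquad\|D\|_k\leq C_k\ell^{-k},\qquad\|\tilde u\|_{k+2}\leq C_k\delta^{1/2}\ell^{-1-k},
\]
and $\frac12g\leq g_{\tilde u}\leq 2g$. Let $\nu$ be a local unit normal of $\tilde u$, and let $\mathrm{II}$ be its second fundamental form. For a covector $w$ of $\R^d$, let $\Theta w$ be the vector tangent to $\tilde u$ with $d\tilde u\cdot\Theta w=w|_{T\widehat\M}$. Then $|\Theta|\leq C$ and
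\begin{equation}\label{e:geom}
|\nabla^{k+1}\nu|+|\nabla^{k+1}\Theta|+|\nabla^k\mathrm{II}|\leq C_k\delta^{1/2}\ell^{-1-k},\qquad k\geq0.
\end{equation}

Regard $D$ and $B=\ell\delta^{-1/2}\mathrm{II}$ as $d\times d$ matrices, extending them to the normal space of $\widehat\M\subset\R^d$ by the identity and by zero respectively. Let $L$ be the normal line bundle of $\tilde u$. Let $s_1,\dots,s_{n+1}$ be the normal components of the standard basis of $\R^{n+1}$. Transfer these objects to $U=\ell^{-1}\Pi^{-1}(\Omega(5\ell))$ by composing with $y\mapsto\Pi(\ell y)$. Then $(B,D)$ is admissible for the frame $(dy_1,\dots,dy_d)$, with all forms active and with constants independent of $u,\delta,\ell,\lambda$. Proposition \ref{p:stage} gives $(v,w)$ with
\begin{gather*}
|v|+|\nabla v|\leq C,\qquad|\nabla^2v|\leq C\lambda^{2+\sigma},\qquad|\nabla^kw|\leq C_k\lambda^{3k},\\
|D-Q_B(v,w)|\leq C\lambda^{2\sigma-2}.
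\end{gather*}

For $x\in\Omega(5\ell)\supset\Omega(8\ell')$ the value $v(x/\ell)$ is a normal vector of $\tilde u$ at $x$. Define
\[
u'(x)=\tilde u(x)+\delta^{1/2}\ell\,v(x/\ell)+\delta\ell\,\Theta(x)w(x/\ell).
\]
Write locally $v=f\nu$, and let $df$ and $\nabla w$ denote derivatives in $y$. Then
\[
du'=d\tilde u+\delta^{1/2}\nu\,df+\delta^{1/2}\ell f\,d\nu+\delta\,\Theta\nabla w+\delta\ell\,(\nabla\Theta)w.
\]
By \eqref{e:geom}, the last four terms are bounded by $C(\lambda)$ times $\delta^{1/2}$, $\delta$, $\delta$ and $\delta^{3/2}$ respectively. Since $d\tilde u\cdot\nu=0$ and $d\tilde u\cdot d\nu=-\nu\cdot\mathrm{II}$, we get on $T\widehat\M$
\[
\big|g_{u'}-g_{\tilde u}-\delta Q_B(v,w)\big|\leq C(\lambda)\delta^{3/2}.
\]
Consequently
\begin{align*}
|g-g_{u'}-\delta'g|&\leq C\ell^\beta+C\delta\lambda^{2\sigma-2}+C(\lambda)\delta^{3/2}\\
&\leq\big(Cc_*+C\lambda^{-\sigma}+C(\lambda)\delta^{1/2}\big)\delta'.
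\end{align*}
Differentiating once more,
\begin{align*}
\|u'\|_2&\leq C\delta^{1/2}\ell^{-1}\lambda^{2+\sigma}+C(\lambda)\delta\ell^{-1}\\
&\leq\big(C\lambda^{-\sigma/2}+C(\lambda)\delta^{1/2}\big)\,\delta'^{1/2}/\ell'.
\end{align*}
With the stated order of choices, $u'$ is $(\delta',\ell')$-short. The bounds on $u'-u$ follow from \eqref{e:moll} and the formulas for $u'$ and $du'$.
\end{proof}

\subsection*{Existence}
Let $u$ be the given short immersion. After a slight contraction and smoothing, we may assume that it is smooth and strictly short. Choose $\delta_0\leq\min\{\delta_*,\frac14\}$ so small that $g_u<(1-2\delta_0)g$. Choose a smooth metric $g_0$ with $\frac78\delta_0g\leq g-g_0\leq\frac98\delta_0g$.

The classical theorem \cite{Nash,Kuiper} provides a $C^1$ isometric immersion of $(\M,g_0)$ within $\eps/4$ of $u$, which is an embedding if $u$ is one. Approximate it closely in $C^1$ by a smooth map $u_0$, and extend $u_0$ smoothly to a neighbourhood of $\M$. For every sufficiently small $\ell_0$, the map $u_0$ is $(\delta_0,\ell_0)$-short. Put
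\[
\delta_q=\delta_0\lambda^{-6\theta_1q},\qquad\ell_q=\ell_0\lambda^{-3q}.
\]
Since $2\theta_1<\beta$, we have $\ell_q^\beta\leq c_*\delta_{q+1}$ for all $q$ if $\ell_0$ is small. Proposition \ref{p:geo} then produces $(\delta_q,\ell_q)$-short maps $u_q$. By interpolation on $\M$,
\[
\|u_{q+1}-u_q\|_{1,\theta}\leq C\delta_q^{1/2}\ell_{q+1}^{-\theta}\leq C(\lambda,\ell_0)\,\lambda^{-3(\theta_1-\theta)q}.
\]
So $u_q$ converges in $C^{1,\theta}(\M)$ to a map $\bar u$, which is isometric by \eqref{e:short}. Moreover
\[
\|\bar u-u_0\|_0\leq C\ell_0,\qquad\|\bar u-u_0\|_1\leq C\delta_0^{1/2},
\]
with $C$ independent of $\delta_0$ and $\ell_0$. For small $\ell_0$ this gives $\|\bar u-u\|_0<\eps$.

Suppose that $u_0$ is an embedding. Since $g_{u_0}\geq g/2$, there is $s>0$ such that $|u_0(x)-u_0(y)|\geq\frac12\operatorname{dist}_g(x,y)$ whenever $\operatorname{dist}_g(x,y)\leq s$. If $\delta_0$ was chosen small, $\bar u-u_0$ is $\frac14$-Lipschitz, so $\bar u$ separates such points. On the remaining pairs $|u_0(x)-u_0(y)|$ has a positive lower bound, and $\bar u$ separates them once $\ell_0$ is small. Hence $\bar u$ is an embedding. This proves Theorem \ref{t:main} and the first part of Theorem \ref{t:rough}.

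\subsection*{Sharpness}
For completeness we include a short proof of the obstruction, based on the commutator estimate of \cite{CDS}. Take a $C^{0,\beta}$ metric which near the origin of some chart equals
\[
g=(1+|x_2|^\beta)\,dx_1^2+dx_2^2+\dots+dx_n^2 .
\]
For a symmetric tensor $h$ put $\mathcal Lh=\partial_{22}h_{11}+\partial_{11}h_{22}-2\partial_{12}h_{12}$. Let $u$ be a $C^{1,\theta}$ isometric immersion in some Euclidean space, and let $\tilde u=u*\varphi_\ell$ in the chart. Then
\[
\mathcal Lg_{\tilde u}=2|\partial_{12}\tilde u|^2-2\,\partial_{11}\tilde u\cdot\partial_{22}\tilde u,
\]
which is bounded by $C\ell^{2\theta-2}$. By \eqref{e:moll} the same bound holds for $\mathcal L(g*\varphi_\ell)$. On the other hand $\mathcal L(g*\varphi_\ell)=\ell^{\beta-2}f(x_2/\ell)$ near the origin, for a fixed function $f\not\equiv0$. Letting $\ell\to0$ gives $2\theta\leq\beta$. This completes the proof of Theorem \ref{t:rough}.\qed

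\begin{thebibliography}{99}

\bibitem{Bor59} Yu. F. Borisov, On the connection between the spatial form of smooth surfaces and their intrinsic geometry, \emph{Vestnik Leningrad. Univ.} \textbf{14} (1959), no. 13, 20--26.

\bibitem{Bor65} Yu. F. Borisov, $C^{1,\alpha}$-isometric immersions of Riemannian spaces, \emph{Dokl. Akad. Nauk SSSR} \textbf{163} (1965).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent, arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen and M. Lewicka, Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$, arXiv:2603.28909.

\bibitem{CI} W. Cao and D. Inauen, Rigidity and flexibility of isometric extensions, \emph{Comment. Math. Helv.} \textbf{99} (2024), 39--80.

\bibitem{CS} W. Cao and L. Sz\'ekelyhidi Jr., Global Nash--Kuiper theorem for compact manifolds, \emph{J. Differential Geom.} \textbf{122} (2022), 35--68; arXiv:1906.08608.

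\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{DI} C. De Lellis and D. Inauen, $C^{1,\alpha}$ isometric embeddings of polar caps, arXiv:1809.04161.

\bibitem{DIS} C. De Lellis, D. Inauen and L. Sz\'ekelyhidi Jr., A Nash--Kuiper theorem for $C^{1,1/5-\delta}$ immersions of surfaces in 3 dimensions, \emph{Rev. Mat. Iberoam.} \textbf{34} (2018), 1119--1152.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} \textbf{193} (2013), 377--407.

\bibitem{Gromov} M. Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems, \emph{Bull. Amer. Math. Soc.} \textbf{54} (2017), 173--245.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

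\bibitem{Inauen} D. Inauen, Flexibility of codimension one $C^{1,\theta}$ isometric immersions, arXiv:2603.08382.

\bibitem{IL} D. Inauen and M. Lewicka, Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds, arXiv:2611.24712.

\bibitem{Isett} P. Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} \textbf{188} (2018), 871--963.

\bibitem{Kallen} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} \textbf{16} (1978), 29--50.

\bibitem{Kuiper} N. H. Kuiper, On $C^1$-isometric imbeddings I, II, \emph{Nederl. Akad. Wetensch. Proc. Ser. A} \textbf{58} (1955), 545--556, 683--689.

\bibitem{LL} M. Lewicka and H. Li, Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films, arXiv:2607.15838.

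\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} \textbf{60} (1954), 383--396.

\end{thebibliography}
\end{document}
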